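\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\bM}{\overline{M}}
\newcommand{\br}{\bar{\rho}}
\newcommand{\sma}{\wedge}
\newcommand{\lar}{\longrightarrow}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
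\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Multiplications on Moore spectra at finite chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We show that the localized Moore spectrum $L_h^f(\bS/p^q)$ is an $E_n$ ring spectrum for $n \leq 2q-c$, where $c$ depends only on $p$ and $h$. The same holds for $B/p^q$ whenever $B$ is an $E_\infty$ ring spectrum of finite height, for example $ku$ or $tmf$. This is twice the range given by Burklund's theorem, and it is optimal up to the constant. The proof uses the Segal conjecture to compare the units of a graded ring spectrum with the fixed points of its smash powers, and in this way turns the main obstruction problem into a linear one.
\end{abstract}

\maketitle

\section{Introduction}
Stasheff's associahedra \cite{St63} measure how far a multiplication is from being coherently associative. Angeltveit \cite{An09} paired them with the cyclohedra to define the cyclic bar construction on an $A_\infty$ algebra, and pointed to configurations of points in an $n$-manifold as the corresponding input for $E_n$ algebras. Before such a construction can be applied to a spectrum, one has to know how much multiplicative structure the spectrum admits.

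The basic test case is the Moore spectrum $\bS/p^q$. It is classical that $\bS/p$ is $A_{p-1}$ but not $A_p$, see \cite[Example 3.3]{An08}. Burklund \cite{Bu22} discovered that for odd $p$ the spectrum $\bS/p^q$ is $E_n$ when $n \leq q-1$, and he suspected that this bound is sharp. In the other direction, Hahn \cite{Ha17} proved that an $E_{2q}$ ring in which $p^q=0$ is $K(1)$-acyclic. Thus the known bounds differ by a factor of two. We close this gap, up to an additive constant, at every finite chromatic height.

Let $L_h^f$ be the localization away from the finite $p$-local spectra of type greater than $h$. We say that a $p$-local $E_\infty$ ring $B$ has \emph{finite height} if for some $h$ the fiber of $B/p \to L_h^f(B/p)$ is bounded above. Every $L_h^f$-local ring has finite height, and so does every truncated ring. So do $ko$, $ku$, $tmf$ and the other rings of finite fp-type \cite{MaRe, HaWi}.

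\begin{theorem} \label{main}
Let $p$ be odd and let $B$ be an $E_\infty$ ring of finite height. There is a constant $c$ such that $B/p^q$ admits an $E_n$ $B$-algebra structure whenever $1 \leq n \leq 2q-c$. In particular this holds for $L_h^f(\bS/p^q)$, for every $h$.
\end{theorem}

Together with Hahn's theorem this gives the following.

\begin{corollary}
If in addition $B$ is not $K(1)$-acyclic, the largest $n$ for which $B/p^q$ is an $E_n$ $B$-algebra is $2q-O(1)$.
\end{corollary}

Hence no obstruction detected at a fixed height can show that Burklund's bound is sharp for all $q$. We do not prove the theorem for the unlocalized sphere or for $p=2$, and our constant depends on the height. Remark \ref{limits} explains where these restrictions enter.

The idea of the proof is as follows. Killing a class $x$ freely as an $E_n$ algebra creates many extra cells, one for each power operation on the cell that kills $x$, and their dimensions grow with $n$. If $x$ has coherent divided powers there is a smaller quotient, whose extra cells have dimensions independent of $n$. These can be removed by Burklund's obstruction theory. Divided powers of $x$ amount to a delooping of the exponential $t \mapsto \exp(xt)$, so finding them is a problem about a spectrum of units. We reduce it to finding equivariant maps out of representation spheres for the groups $(\Z/p)^N$, with bounds that do not depend on $N$.

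\subsection*{Organization}
Section \ref{operations} computes the homogeneous stable operations on $E_\infty$ rings and applies the result to units. Section \ref{smash} constructs a map from the fixed points of a modified smash power to the units. Section \ref{filtered} collects what we need about the Adams filtration of the sphere and constructs a localization of it. In section \ref{divided} we solve the equivariant problem and obtain the divided powers. Section \ref{quotients} passes to quotients and proves Theorem \ref{main}.

\section{Stable operations and units} \label{operations}
From now on $p$ is odd, all spectra are $p$-local, and $X^\wedge$ denotes $p$-completion. We work with $\infty$-categories as in \cite{HA}, and equivariant spectra are genuine unless we speak of a spectrum with a group action. We write $D_k$ for the $k$th extended power, $\br_G$ for the reduced real regular representation of $G$, and $a : S^0 \to S^{\br_G}$ for its Euler class.

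Let $V$ be an elementary abelian $p$-group. The \emph{corank} of $H \leq V$ is the rank of $V/H$, and $\cF_j$ is the family of subgroups of corank greater than $j$. Let $\tE[H]$ be the based $V$-space whose $K$-fixed points are $S^0$ for $K \geq H$ and are contractible otherwise, and put $P_H=E(V/H)_+ \sma \tE[H]$. The cofiber of $E\cF_{j+} \to E\cF_{j-1+}$ is the wedge of the $P_H$ with $H$ of corank $j$. For a $V$-spectrum $X$, the object $P_H \sma X$ is functorially determined by the spectrum $\Phi^H X$ with its $V/H$-action, and $(P_H \sma X)^V=(\Phi^H X)_{hV/H}$. We call this the \emph{corank filtration}.

\subsection*{Stable operations}
A \emph{graded algebra} is a nonunital $E_\infty$ algebra $A=(A_r)_{r \geq 1}$ in graded spectra. We call $r$ the weight. We write $A_+$ for the unitalization, and $A \boxtimes A'$ for the graded algebra with components $A_r \otimes A'_r$. Let $\A$ be the category of connective graded algebras, bounded in size by a large cardinal. Let $\Nat$ denote the spectrum of natural transformations between functors from $\A$ to spectra, and put $G_r(A)=A_r^\wedge$.

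\begin{lemma} \label{yoneda}
For any spectrum $X$, the spectrum $\Nat(\Sigma^\infty \Omega^\infty \Sigma^d A_s,(A_r \otimes X)^\wedge)$ is $(D_k S^{-d} \otimes X)^\wedge$ if $r=ks$. It is zero if $s$ does not divide $r$.
\end{lemma}

\begin{proof}
Let $S^d_\bullet$ be a finite simplicial $d$-sphere. Since $A_s$ is connective, $\Omega^\infty \Sigma^d A_s$ is the realization of $\Omega^\infty(S^d_\bullet \otimes A_s)$. In each simplicial degree this functor is corepresented in $\A$, by the free algebra on the reduced spherical cochains $C^\bullet$ of $S^d_\bullet$ placed in weight $s$. So the answer is zero unless $r=ks$, and then it is $\Tot (D_k C^\bullet \otimes X)^\wedge$. Now $(C^\bullet)^{\otimes k}$ consists of the cochains on the finite simplicial set $(S^d_\bullet)^{\sma k}$. Its totalization is therefore a finite limit, and commutes with the exact functor $((-)_{h\Sigma_k} \otimes X)^\wedge$.
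\end{proof}

The spectra in the next proposition are the $p$-complete versions of the fixed weight parts of the algebra of stable power operations of Glasman and Lawson \cite{GlLa}. The calculation follows Carlsson's analysis of free and singular parts in \cite{Ca84}.

\begin{proposition} \label{pow}
The spectrum $\Nat(G_s,G_r)$ is $\bS^\wedge$ if $r=s$, is $\Sigma^{-1}\bS^\wedge$ if $r=ps$, and is zero otherwise.
\end{proposition}

\begin{proof}
We have $A_s=\varinjlim \Sigma^{-d}\Sigma^\infty \Omega^\infty \Sigma^d A_s$. By Lemma \ref{yoneda} we may assume that $r=ks$ with $k>1$, and we have to compute
\[
\varprojlim_d \, (\Sigma^d D_k S^{-d})^\wedge \simeq \big(F(S^{\infty W},E\Sigma_{k+})^{\Sigma_k}\big)^\wedge,
\]
where $W$ is the reduced permutation representation. The $K$-fixed points of $S^{\infty W}$ are $S^0$ if $K$ is transitive and are contractible otherwise. Filtering by adjacent families gives a finite filtration with one quotient $T(K)^{hN(K)/K}$ for each conjugacy class of transitive subgroups, where
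\[
T(K)=\big(F(S^{\infty \br_K},EK_+)^K\big)^\wedge=\varprojlim_d \big((S^{-d\br_K})_{hK}\big)^\wedge.
\]

Suppose $K$ is not an elementary abelian $p$-group. The mod $p$ Euler class of $2\br_K$ vanishes on all proper subgroups, so it is nilpotent by Quillen's theorem \cite{Qu71}. Hence $\varprojlim_d (S^{-d\br_K} \otimes X)_{hK}$ vanishes for $X=\F_p$, and so for each Postnikov section of $\bS/p$. Homotopy orbits commute with the limit of a Postnikov tower, so it also vanishes for $X=\bS/p$. Thus $T(K)=0$. (This is how the Tate orbit lemma is proved in \cite{NiSc}.)

Otherwise $K=V$ is elementary abelian of rank $j \geq 1$. It acts freely, so $k=p^j$ and $N(V)/V=GL(V)$. The Segal conjecture \cite{AGM, Ca84} says that $X^V \to X^{hV}$ is a $p$-adic equivalence for finite $V$-spectra $X$. Since $S^{\infty\br_V}$ is nonequivariantly contractible, it follows that
\begin{equation} \label{segal}
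\big(F(S^{\infty\br_V},\bS)^V\big)^\wedge=0.
\end{equation}
Therefore $\Sigma T(V)$ is the completion of $F(S^{\infty\br_V},\tE V)^V$. Inspecting geometric fixed points shows that $\tE V$ is the stable limit of the $\tE[H]$ over the poset of nonzero subgroups $H$. By (\ref{segal}) for $V/H$, the completion of $F(S^{\infty\br_V},\tE[H])^V$ is zero for $H \neq V$, while it is $\bS^\wedge$ for $H=V$. So $\Sigma^2 T(V)$ is the spectrum of reduced $\bS^\wedge$-valued cochains on the Tits building of $V$, naturally in $V$.

If $j=1$ the building is empty, and $T(V)=\Sigma^{-1}\bS^\wedge$ with trivial action of the group $\F_p^\times$. If $j \geq 2$, then $T(V)$ is a wedge of spheres whose homology is the dual Steinberg module. This module is projective and has no invariants mod $p$, so $T(V)^{hGL(V)}=0$.
\end{proof}

\subsection*{Units}
For $A \in \A$ let
\[
U_M(A)=\fib\big(gl_1(\bS^\wedge \oplus A_1^\wedge \oplus \cdots \oplus A_M^\wedge) \lar gl_1 \bS^\wedge\big).
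\]
The fiber of $U_r \to U_{r-1}$ is $G_r$, because the ideal $A_r^\wedge$ of the truncated ring is a trivial algebra. We will test natural transformations on the discrete algebra $t\F_p[t]$, where $t$ has weight $1$. On it, $U_M$ is the group $1+t\F_p[t]$ modulo $t^{M+1}$.

\begin{lemma} \label{acyclic}
If $M \geq ps$ then $\Nat(G_s,U_M)=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{pow} only the layers $G_s$ and $G_{ps}$ contribute. The identity of $G_s$ lifts uniquely to a map $G_s \to U_{ps-1}$. We must show that the obstruction to lifting it to $U_{ps}$, an element of $\pi_0\Nat(G_s,\Sigma G_{ps})=\Z_p$, is a unit. If it were divisible by $p$ it would vanish on $t\F_p[t]$. We would then get a series $1+t^s+\cdots$ whose $p$th power is $1$ modulo $t^{ps+1}$. But its $p$th power is $1+t^{ps}+\cdots$.
\end{proof}

\section{Smash powers} \label{smash}
Let $V=\F_p^N$. The geometric fixed points of the smash power $A_1^{\sma V}$ are smaller smash powers. In this section we use the multiplication of $A$ to replace each of them by a component of $A$. The gluing maps of the resulting $V$-spectrum are graded versions of the Frobenius maps of \cite{NiSc, Yu23}.

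\subsection*{The construction}
We represent a graded algebra, connective or not, by a strictly commutative one in orthogonal spectra with flat components. Recall from \cite{BDS} that if $X$ is flat and a finite group $H$ acts freely on a finite set $S$, then $\Phi^H(X^{\sma S}) \simeq X^{\sma S/H}$.

For $I \subset \{1,\ldots,N\}$ let $V_I \leq V$ be the corresponding coordinate subgroup, and let
\[
X_I=(A_{p^{|I|}})^{\sma V/V_I},
\]
with $V$ permuting the factors. For $I \subset I'$, multiplication gives a $V$-map $X_I \to X_{I'}$.

For $H \leq V$ let $I(H)$ be the set of those $i$ which are not the position of the first nonzero coordinate of any vector in $H$. Then $V=H \oplus V_{I(H)}$, and $I(H)$ grows when $H$ shrinks. So the subgroups $H$ with $I \subset I(H)$ form a family. Let $E_I$ be a functorial model for its universal space. For $I \subset I'$ we have a map $E_{I'} \to E_I$.

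\begin{definition}
Let $Y(A)$ be the homotopy coend $\hocolim_{I \subset I'} E_{I'+} \sma X_I$.
\end{definition}

\begin{lemma} \label{geom}
If $H$ has corank $j$, then $\Phi^H Y(A) \simeq A_{p^j}$ with trivial $V/H$-action, naturally in $A$. There are natural maps
\[
A_1^{\sma V} \lar Y(A), \qquad (A'_1)^{\sma V} \sma Y(A) \lar Y(A' \boxtimes A)
\]
which induce the identity on $\Phi^V$.
\end{lemma}

\begin{proof}
The functor $I' \mapsto E_{I'}^H$ is represented by $I(H)$, so $\Phi^H Y(A) \simeq \Phi^H X_{I(H)}$. The group $H$ acts freely and transitively on $V/V_{I(H)}$, and its complement $V_{I(H)}$ acts trivially. This gives the first statement. The first map is the inclusion of the term $I=I'=\varnothing$. The second is induced by the multiplications $(A'_1)^{\sma V} \to (A'_{p^{|I|}})^{\sma V/V_I}$.
\end{proof}

In particular $Y$ preserves equivalences, so it defines a functor on the $\infty$-category of graded algebras.

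\subsection*{The map to the units}
The next result should be compared with the classical descriptions of Witt vectors in terms of Burnside rings \cite{DrSi} and in terms of power series.

\begin{proposition} \label{artinhasse}
For $A \in \A$ there is a natural map $\varphi : Y(A)^V \to U_{p^N}(A)$ whose projection to $U_1(A)=A_1^\wedge$ is the geometric fixed point map.
\end{proposition}

\begin{proof}
The corank filtration of $Y(A)^V$ has a quotient $A_{p^j} \otimes B(V/H)_+$ for each $H$ of corank $j$. By Lemma \ref{acyclic}, those with $j<N$ have no natural maps to $U_{p^N}$ in any degree. Hence the composite
\[
A_{p^N} \otimes BV_+ \lar A_{p^N}^\wedge \lar U_{p^N}(A)
\]
extends uniquely to a natural map $\varphi$ on $Y(A)^V$. By Proposition \ref{pow}, $\varphi$ takes the part of corank at least $j$ to weights at least $p^j$. Its projection to $U_1$ is $\lambda$ times the geometric fixed point map, for some $\lambda \in \Z_p$. It suffices to show that $\lambda$ is a unit, since we can then divide $\varphi$ by it.

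Take $A=t\F_p[t]$. Let $e_H \in \pi_0 Y(A)^V$ be the product of the Burnside class $[V/H]$ with the class $t^{\sma V} : \bS \to A_1^{\sma V} \to Y(A)$. If $H$ has corank $j$ then
\[
\varphi(e_H)=1+\lambda_H t^{p^j}+\cdots, \qquad \lambda_H \in \F_p.
\]
Here $\lambda_0=1$, and $\lambda_V$ is the reduction of $\lambda$.

Let $H \neq 0$. Since $pt=0$, the $H$-set $\Map(H,\{1,\ldots,p\})$ annihilates $t^{\sma H}$, and hence the restriction of $t^{\sma V}$ to $H$. This $H$-set has $p$ fixed points, and $p^{p-1}-1$ orbits $H/H'$ for each subgroup $H'$ of index $p$. All its other orbits are larger. Transferring the relation to $V$ and applying $\varphi$, we get
\[
\varphi(e_H)^p \prod_{H'} \varphi(e_{H'})^{p^{p-1}-1} \equiv 1 \pmod{t^{p^{j+1}+1}}.
\]
Thus $\lambda_H=\sum_{H'} \lambda_{H'}$. The number of $H'$ is congruent to $1$ mod $p$, so by induction every $\lambda_H$ is $1$.
\end{proof}

\section{Filtered spheres} \label{filtered}
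A filtered spectrum $X$ has components $X_u$ for $u \in \Z$ and maps $\tau : X_{u+1} \to X_u$. For $\lambda>0$ we say that $X$ has \emph{slope} $\lambda$ if there is a constant $c$ such that every $X_u$ is $(\lambda u-c)$-connective. If $X$ is complete, this can be checked on the associated graded $X/\tau$. A self-map of \emph{bidegree} $(d,u)$ sends $\pi_e X_v$ to $\pi_{e+d}X_{v+u}$. If $X$ has slope $\lambda$ and $d<\lambda u$, such a map is locally nilpotent on homotopy groups.

\subsection*{The Adams filtration}
Let $F^\sigma=\F_p^{\otimes (\sigma+1)}$ be the cosimplicial Adams resolution. For a finite spectrum $T$ put
\[
R_u=\Tot \tau_{\geq u}F^\bullet, \qquad (\nu T)_u=\Tot \tau_{\geq u}(T \otimes F^\bullet).
\]
We use the following standard facts \cite{Ps23, BHS, BHS2}. The filtered $E_\infty$ ring $R$ is complete, and $R_u=\bS^\wedge$ for $u \leq 0$. The $R$-module $\nu T$ is compact. Modules over $R/\tau$ form the stable category of comodules over the dual Steenrod algebra, and $\pi_d(\nu T/\tau)_u=\Ext^{u-d,u}(\F_p,H_*T)$. A self-map of $T$ of degree $d$ and Adams filtration $\sigma$ lifts to a self-map of $\nu T$ of bidegree $(d,d+\sigma)$.

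In positive stems $\Ext(\F_p,\F_p)$ has a vanishing line of slope $1/(2p-2) \leq 1/4$ in the usual Adams chart \cite[Theorem 3.4.5]{Ra86}. Hence for $u \geq 0$ the spectrum $R_u$ is connective, its higher homotopy groups are finite, and for some constant $c$
\begin{equation} \label{adams}
\pi_0R_u=p^u\Z_p, \qquad \pi_dR_u=0 \quad \text{for } 0<d<\tfrac45u-c.
\end{equation}

If $H_*T$ lies in degrees $[-D,D]$, the universal property of connective covers gives maps
\begin{equation} \label{compare}
T \otimes \tau_{\geq u}F^\bullet \lar \tau_{\geq u-D}(T \otimes F^\bullet) \lar T \otimes \tau_{\geq u-2D}F^\bullet
\end{equation}
of modules over $\tau_{\geq *}F^\bullet$, with composite $\tau^{2D}$. They are equivariant for any group acting on $T$.

\subsection*{Equivariant Smith complexes}
Write $V_j=\F_p^j$. Applying Smith's idempotents to equivariant lens spaces, as in the next proof, is an idea of Kuhn and Lloyd \cite{KuLl}.

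\begin{lemma} \label{smith}
For each $j \geq 1$ there is a compact $V_j$-spectrum $T_j$ with the following properties.
\begin{enumerate}
\item The group $\pi_0\Phi^{V_j}T_j$ is rationally nonzero.
\item As an $\F_p$-module with $V_j$-action, $\F_p \otimes T_j$ is equivalent to one with trivial action.
\item For some $c$ we have $\Ext^{\sigma,t}(\F_p,H_*T_j)=0$ when $t-\sigma<(2p^j-2)\sigma-c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Smith's theorem \cite[Theorem C.3.2 and Lemma 6.3.1]{Ra92} says the following. Let $X$ be a finite complex such that $Q_0,\ldots,Q_{j-1}$ and $P^0_1,\ldots,P^0_j$ act nontrivially on $H^*X$, and such that the Atiyah-Hirzebruch spectral sequence for $K(j)^*X$ collapses. Then there is an idempotent $e \in \Z_{(p)}[\Sigma_k]$, for some $k$, such that $eX^{\sma k}$ is nonzero and satisfies (3).

Let $L=S(\mathbb{C}[V_j])/\mu_p$, a lens space of dimension $2p^j-1$ with an action of $V_j$. Let $X=L_+ \vee \mathbb{C}P^{p^j}$, with trivial action on the second summand. This complex satisfies the hypotheses. The fixed set of $L$ consists of $p^j$ circles. So $X^{V_j}$ has torsion free homology, with the same even and odd mod $p$ ranks as $X$. The rank of $eH_*(X)^{\otimes k}$ depends only on these two numbers. Hence $\Phi^{V_j}(eX^{\sma k})=e(X^{V_j})^{\sma k}$ is rationally nonzero, and we let $T_j$ be a suitable desuspension of $eX^{\sma k}$.

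The covering $S(\mathbb{C}[V_j]) \to L$ is equivariant, so all mod $p$ cohomology classes of $X$ extend to its Borel construction. This property passes to smash powers and retracts, and it is equivalent to (2).
\end{proof}

\begin{lemma} \label{factor}
Let $T$ be a compact $V_j$-spectrum, $j \geq 0$, with $\pi_0\Phi^{V_j}T$ rationally nonzero. Then for some $c$ the map $p^ca : S^0 \to S^{\br_{V_j}}$ factors through $T$.
\end{lemma}

\begin{proof}
Rational $V_j$-spectra split according to their geometric fixed points. So there are maps $S^0 \to T \to S^0$ whose composite has degree $p^c$ on $\Phi^{V_j}$, for some $c$. In the Burnside ring this composite differs from $p^c$ by transfers from proper subgroups, and these annihilate $a$.
\end{proof}

\subsection*{A localization}
Fix $h \geq 1$, and put $J=h+1$ and $\lambda=(2p^J-2)/(2p^J-1)$. Note that $\lambda>4/5$.

We need Palmieri's periodicity theorem \cite[Chapter 2]{Pa01}. It says that a finite complex of comodules has a self-map parallel to its vanishing line, whose cofiber has a vanishing line of the next smaller slope in an explicit sequence tending to zero. Iterating it gives compact $R/\tau$-modules $\Theta_0=R/\tau,\Theta_1,\ldots,\Theta_l$ such that $\Theta_l$ has slope $\lambda$ in our sense, and each $\Theta_i$ is the cofiber of a self-map $\theta_i$ of $\Theta_{i-1}$ of bidegree $(d_i,u_i)$ with $d_i<\lambda u_i$. Localizations defined by vanishing lines are also studied in \cite{Kr18}.

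\begin{proposition} \label{local}
There is a filtered $E_\infty$ $R$-algebra $\tR$ with the following properties, where $C$ is the fiber of $R \to \tR$.
\begin{enumerate}
\item $C$ has slope $\lambda$, and each $C_u$ has finite homotopy groups.
\item Each $C_u$ is $L_h^f$-acyclic.
\item For some $D$, all the maps $\tau^D : T_J \otimes \tR_{u+D} \to T_J \otimes \tR_u$ are null as maps of spectra with $V_J$-action.
\end{enumerate}
\end{proposition}

\begin{proof}
The compact $R$-modules of slope $\lambda$ form a thick ideal. Let $C' \to R \to R'$ be the fiber sequence of the finite localization away from it, and let $\tR$ be the $\tau$-completion of $R'$. Then $C$ is the $\tau$-completion of $C'$.

We show by downward induction that $C' \otimes_R \Theta_i$ has slope $\lambda$ and finite homotopy groups. For $i=l$ this object is $\Theta_l$. Assume the claim for $i$, and let $X=C' \otimes_R \Theta_{i-1}$. As $X$ is a filtered colimit of objects of slope $\lambda$, the map $\theta_i$ is locally nilpotent on its homotopy groups. By the claim for the cofiber, $\theta_i$ is injective on $\pi_dX_u$ in a region $d<\lambda u-c$. It also preserves this region, so the groups there vanish. In every bidegree $\theta_i$ has finite kernel, and some power of it lands in the vanishing region, so all the groups are finite. The case $i=0$ concerns $C/\tau$, and gives (1).

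For $1 \leq i \leq h$, Hopkins and Smith \cite{HoSm} construct a finite spectrum $T$ of type $i$ with a $v_i$ self-map $v$ of degree $e(2p^i-2)$ and Adams filtration $e$. Its lift to $\nu T$ has bidegree $(d,u)$ with $d<\lambda u$, so it is locally nilpotent on the homotopy groups of $\nu T \otimes_R C$. Thus $v^{-1}T \otimes C[\tau^{-1}]=0$. Also $C[\tau^{-1}]$ is rationally trivial, so it is $L_h^f$-acyclic. The cofiber of $C_u \to C[\tau^{-1}]$ is built from the $\F_p$-modules $(C/\tau)_{u'}$, which are acyclic as well. This gives (2).

By Lemma \ref{smith}(3), $\nu T_J$ has slope $\lambda$, so $\nu T_J \otimes_R R'=0$. Since $\nu T_J$ is dualizable, also $\nu T_J \otimes_R \tR=0$. Now (3) follows by totalizing (\ref{compare}) and tensoring with $\tR$.
\end{proof}

In particular, for large $u$ the spectrum $\tR_u$ is connective, has finite higher homotopy groups, and satisfies (\ref{adams}).

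\section{Divided powers} \label{divided}
In this section a \emph{constant} depends only on $p$ and $h$. For a real number $v>0$ let $\tR(v)$ be the graded algebra with $\tR(v)_r=\tR_{\lceil vr \rceil}$. We use the same notation for other filtered rings. For $v' \leq v$ there is a map $\tR(v) \to \tR(v')$.

\subsection*{The equivariant problem}
\begin{proposition} \label{lift}
There is a constant $c_0$ such that for every integer $w \geq 1$ and every $V=\F_p^N$, the class $p^{w+c_0} \in \pi_0\tR_w$ is in the image of
\[
\Phi^V : \pi_0\big(S^{-2w\br_V} \sma Y(\tR(w))\big)^V \lar \pi_0\tR_w.
\]
\end{proposition}

\begin{proof}
By a \emph{$j$-lift} of $x \in \pi_0A_1$ we mean a preimage of $x$ in
\[
\pi_0\big(\tE\cF_j \sma S^{-m\br_V} \sma Y(A)\big)^V.
\]
Thus $x$ is its own $0$-lift, and we want an $N$-lift. Let $R^s_u$ be the fiber of $\Tot\tau_{\geq u}F^\bullet \to \Tot^{s-1}\tau_{\geq u}F^\bullet$. For fixed $s$ this is a nonunital filtered $E_\infty$ ring. We start with
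\[
m=2w+2J+1, \qquad s=v=w+c_1, \qquad A=R^s(v), \qquad x=p^v,
\]
where $c_1$ is a large constant. The class $p^v \in \pi_0R_v$ lifts to $R^v_v$ because $\Tot^{v-1}\tau_{\geq v}F^\bullet$ is $1$-connective.

We will make $2J+1$ steps. In each of them we multiply the lift by $p^ca$ for a constant $c$, which lowers $m$ by one, and we lower $s$ and $v$ by constants. None of these constants depends on $c_1$, so we can choose $c_1$ to make the final value of $v$ at least $w$. The proposition then follows by lowering $v$ to $w$.

\smallskip
\emph{Coranks at most $J$.} Suppose we have a $(j-1)$-lift, with $1 \leq j \leq J$. Write $\br=\br_{V_j}$ and $u=vp^j$. The obstruction to a $j$-lift has one component in $\pi_{-1}(S^{-m\br} \otimes R^s_u)_{hV_j}$ for each subgroup of corank $j$. By Lemma \ref{factor}, multiplication by $p^ca$ factors through $T_j$ on each of these groups. So it is enough to show that
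\begin{equation} \label{low}
(T_j \otimes S^{-m\br} \otimes R^s_u)_{hV_j} \lar (T_j \otimes S^{-m\br} \otimes R^{s-1}_{u-2D})_{hV_j}
\end{equation}
is zero on $\pi_{-1}$, where $H_*T_j$ lies in degrees $[-D,D]$. Put
\[
X^\bullet=\big(S^{-m\br} \otimes \tau_{\geq u-D}(T_j \otimes F^\bullet)\big)_{hV_j},
\]
and write $\Tot^{\geq s}$ for the fiber of $\Tot \to \Tot^{s-1}$. The Tot towers involved are uniformly bounded below, so their limits commute with homotopy orbits. By (\ref{compare}), the map (\ref{low}) factors through $\Tot^{\geq s}X^\bullet \to \Tot^{\geq s-1}X^\bullet$.

By Lemma \ref{smith}(2) and the Thom isomorphism, the homotopy orbit spectral sequence of each $X^\sigma$ collapses. Hence the cohomology $H^\sigma(\pi_tX^\bullet)$ is built from subquotients of sums of the groups $\Ext^{\sigma,t'}(\F_p,H_*T_j)$ with $t' \leq t+m(p^j-1)$. By Lemma \ref{smith}(3) it vanishes for $t-\sigma=-1$ as soon as $\sigma$ exceeds $m/2$ by a constant. If $c_1$ is large, this holds for all $\sigma \geq s$. So the image in $\pi_{-1}\Tot^{\geq s-1}X^\bullet$ of any class from $\Tot^{\geq s}X^\bullet$ comes from $\Tot^{\geq \sigma}X^\bullet$ for every $\sigma$. The finite stages of the tower have finite homotopy groups, so this image is zero.

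After $J$ steps we have a $J$-lift, which we push forward to $A=\tR(v)$.

\smallskip
\emph{Coranks greater than $J$.} The $J$-lift extends uniquely to a $V$-map out of $\tE\cF_J$. Its boundary is a map
\[
o : \tE\cF_J \lar X(v)=\Sigma E\cF_{J+} \sma S^{-m\br_V} \sma Y(\tR(v)),
\]
and it suffices to make $o$ null. Suppose $o$ factors through $\tE\cF_i$, where $0 \leq i \leq J$. We show that after one step it factors through $\tE\cF_{i-1}$. As $\tE\cF_{-1}$ is contractible, this will finish the proof.

We have to kill the restrictions $P_H \to X(v)$ for all $H$ of corank $i$. Let $T=\Phi^{V_{J-i}}T_J$, a compact $V_i$-spectrum satisfying the hypothesis of Lemma \ref{factor}. Inflate it to $V$ along an isomorphism $V/H \cong V_i$. The Euler class of $V$ is a multiple of that of $V/H$. So after multiplication by $p^ca$, our restriction factors through a map
\[
o_H : P_H \lar T \sma X(v).
\]
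The corank filtration of $X(v)$ has quotients
\[
X_K=P_K \sma \Sigma S^{-m\br_V} \sma \tR_{\lceil vp^j \rceil},
\]
where $K$ has corank $j>J$. We claim that $\tau^D$ acts as zero on $[P_H,T \sma X_K]^V$, with $D$ as in Proposition \ref{local}(3).

If $K \not\leq H$ this group vanishes, since $P_H \sma \tE[K]=0$. If $K \leq H$, choose $K \leq H' \leq H$ with $H'$ of corank $J$. Choose an isomorphism $V/H' \cong V_J$ which carries $H/H'$ to $V_{J-i}$ and induces the given isomorphism on $V/H$. Use it to inflate $T_J$ to $V$. Then $T$ and $T_J$ have the same geometric $H$-fixed points as $V/H$-spectra, and so do their duals. Hence
\[
[P_H,T \sma X_K]^V \cong [P_H,T_J \sma X_K]^V,
\]
naturally in $X_K$. On $T_J \sma X_K$ the map $\tau^D$ is null by Proposition \ref{local}(3). This proves the claim.

Now suppose $o_H$ lifts to the part of corank at least $j$. Lowering $v$ by $(D+1)p^{-j}$ lowers $\lceil vp^j \rceil$ by at least $D$. By the claim, $o_H$ then lifts to the part of corank at least $j+1$. Doing this for $j=J+1,\ldots,N$ makes every $o_H$ null. In total we have lowered $v$ by less than $D+1$, whatever the value of $N$.
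\end{proof}

\subsection*{The divided power algebra}
We need a category in which the dual of $B\Sigma_r$ has cells in nonpositive dimensions. Let $\E$ be the $p$-completion of $\mathrm{Ind}(\mathrm{Sp}^{op})$, where again we bound the size of spectra. This is a stable, presentably symmetric monoidal category with unit $\one$. The Yoneda embedding $\bD : \mathrm{Sp}^{op} \to \E$ is exact and symmetric monoidal. The $p$-complete spectra form a full symmetric monoidal subcategory of $\E$, and for such a spectrum $X$ we have
\begin{equation} \label{pairing}
\Map_\E(\bD Z,X) \simeq \Omega^\infty(Z \otimes X)^\wedge.
\end{equation}

Let $H$ be the free graded algebra on $S^0$ in weight $1$. It corepresents the additive group $A' \mapsto \Omega^\infty A'_1$, so $H_+$ is a bialgebra. Let
\[
\Gamma=\bD(H_+), \qquad \Gamma_r=\bD(\Sigma^\infty_+B\Sigma_r).
\]
This is a graded $E_\infty$ algebra in $\E$. For $r<p$ we have $\Gamma_r=\one$, and the $r$th power of the generator of $\Gamma_1$ is $r!$ times the generator of $\Gamma_r$.

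\begin{proposition} \label{pd}
For all large integers $w$ there is a map of graded $E_{2w}$ algebras $\Gamma \to \tR(w)_+$ which is $x=p^{w+c_0}$ in weight $1$.
\end{proposition}

\begin{proof}
Put $m=2w$ and $A=\tR(w)$, which is connective. Let $A'$ be free on $S^{-m}$ in weight $1$, so that $(A'_1)^{\sma V}=\Sigma^{-m}S^{-m\br_V}$. Proposition \ref{lift} and Lemma \ref{geom} give a class in $\pi_{-m}Y(A' \boxtimes A)^V$. By the Yoneda lemma this is a pointed natural transformation $\Omega^\infty\Sigma^mA'_1 \to \Omega^\infty\Sigma^mY(A' \boxtimes A)^V$ on all graded algebras $A'$. Restrict it to $\A$ and compose with the map of Proposition \ref{artinhasse}. Since $N$ is arbitrary, we get for every $M$ a pointed natural transformation
\[
\Omega^\infty\Sigma^mA'_1 \lar \Omega^\infty\Sigma^mU_M(A' \boxtimes A)
\]
which is multiplication by $x$ in weight $1$.

For $r \geq 2$ the groups $\pi_0(\Sigma^mD_rS^{-m} \otimes A_r)^\wedge$ are finite. So by Lemma \ref{yoneda} there are only finitely many homotopy classes of such transformations for each $M$. We can therefore choose them compatibly and pass to the limit. Looping $m$ times gives a natural $E_m$ map
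\[
\Omega^\infty A'_1 \lar \Omega^\infty \varprojlim_M U_M(A' \boxtimes A).
\]
The target consists of the power series with constant term $1$ in the multiplicative monoid $\prod_{r \geq 0}\Omega^\infty(A'_{+,r} \otimes A_{+,r})^\wedge$. By (\ref{pairing}), this monoid is the space of graded maps $\bD(A'_+) \to A_+$ under convolution.

The functor $A' \mapsto \bD(A'_+)$ is symmetric monoidal for the cartesian structure on $\A^{op}$. So, by the monoidal Yoneda lemma \cite[\S 4.8.1]{HA}, an $E_m$ map from the monoid represented by $H$ to this convolution monoid is the same as an $E_m$ algebra map $\bD(H_+) \to A_+$.
\end{proof}

\section{Quotients} \label{quotients}
Let $q$ be large. We put
\[
w=q-2c_0, \qquad n=2(q-c_0)-2, \qquad A=\tR(w)_+, \qquad x=p^q \in \pi_0A_1,
\]
and we work with graded objects of $\E$, so that $A_0=\one$. We write $Z(r)$ for $Z$ placed in weight $r$.

By (\ref{adams}), $\pi_0A=\Z_p[z]$ with $z$ in weight $1$, and $x=p^{2c_0}z$. Let $\bM$ be the discrete graded ring $\pi_0A/x$, and let $F$ be the fiber of $A/x \to \bM$. For $r \geq 2$, the spectrum $F_r$ is $(\frac45w(r-1)-c)$-connective for a constant $c$. Since $n/3$ differs from $\frac23w$ by a constant, we may assume $q$ is so large that
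\begin{equation} \label{conn}
F_r \text{ is } \big(2r+\tfrac13n(r-1)\big)\text{-connective for all } r \geq 3.
\end{equation}

An object of $\E$ has \emph{dimension at most $d$} if it is built by finitely many extensions from objects $\bD Z$ with $Z$ $(-d)$-connective. Dimension is subadditive under tensor products. By (\ref{pairing}), every map from such an object to a $(d+1)$-connective spectrum is null. The \emph{cells} of a nonnegatively graded $A$-module $M$ are the components of $\one \otimes_A M$. If $M$ has no cells in weights below $r$, then $M$ vanishes in those weights and $M_r$ is its cell of weight $r$.

\subsection*{A quotient with small cells}
\begin{lemma} \label{koszul}
There is a map $Q \to \bM$ of graded $E_{n+1}$ $A$-algebras with the following properties. The unit of $Q$ extends to an $A$-module map $A/x \to Q$. The cofiber of this map has no cells in weights below $3$, and its cell of weight $r$ has dimension at most $r$.
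\end{lemma}

\begin{proof}
Proposition \ref{pd} gives an $E_{n+2}$ map $\Gamma \to \tR(q-c_0)_+ \to A$ which is $x$ in weight $1$. Let $Q=A \otimes_\Gamma \one$, an $E_{n+1}$ $A$-algebra.

On $\pi_0$ in weight $r \geq 1$, the map $\tR(q-c_0)_+ \to \bM$ is $p^{c_0r} : \Z_p \to \Z/p^{2c_0}$. So it factors through the discrete ring $\Z_p \oplus \Z/p^{c_0}(1)$, in which $x=0$. An $E_{n+2}$ map from $\Gamma$ to a ring concentrated in weights $0$ and $1$ is determined by its weight $1$ component. Hence $\Gamma \to \bM$ factors through the augmentation as an $E_{n+2}$ map, and this gives the map $Q \to \bM$.

The cells of $Q$ are the components of the bar construction $\one \otimes_\Gamma \one$. Its weight $r$ part is built from the objects $\Sigma^k\Gamma_{r_1} \otimes \cdots \otimes \Gamma_{r_k}$ with $r_i \geq 1$ and $\sum r_i=r$, so it has dimension at most $r$. In weight $2$ it is zero, because $\Gamma_1 \otimes \Gamma_1 \to \Gamma_2$ has degree $2$ and $p$ is odd. The cells of weights $0$ and $1$ form the module $A/x$.
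\end{proof}

\subsection*{Removing the extra cells}
\begin{lemma} \label{module}
The map $Q \to \bM$ factors through a $Q$-module $M$ such that $A/x \to Q \to M$ is an equivalence. The fiber $X$ of $Q \to M$ has an exhaustive filtration with quotients $Q \otimes Z_r(r)$ for $r \geq 3$, where $Z_r$ has dimension at most $2r-1$.
\end{lemma}

\begin{proof}
We construct $Q$-modules $Q=M^3 \to M^4 \to \cdots$ over $\bM$. The cofiber of $A/x \to M^r$ will have no cells in weights below $r$, and its cell of weight $s$ will have dimension at most $2s-1$.

Given $M^r$, let $Z_r$ be the cell of weight $r$ of this cofiber. There is a cofiber sequence
\[
F_r \lar \fib(M^r_r \to \bM_r) \lar Z_r,
\]
which splits by (\ref{conn}). Use a splitting to define $M^{r+1}$ as the cofiber of $Q \otimes Z_r(r) \to M^r$. It comes with a map to $\bM$. This removes the cell of weight $r$. In each weight $s>r$ it adds an object of dimension at most $(s-r)+(2r-1)+1 \leq 2s-1$. Let $M$ be the colimit of the $M^r$.
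\end{proof}

We now recall Burklund's obstruction theory \cite[Proposition 2.4, Lemma 2.6 and Remark 1.6]{Bu22}. Let $X \to \one$ be a map to the unit of a stably $E_n$-monoidal category, $n \geq 2$, with cofiber $M$. Then $M$ admits an $E_n$ algebra structure if
\begin{equation} \label{burklund}
\big[\Sigma^{k(n+1)-n-2-i}X^{\otimes k},M\big]=0 \qquad \text{for all } k \geq 2 \text{ and } i \geq 0.
\end{equation}

\begin{proposition} \label{algebra}
The module $A/x$ admits the structure of a graded $E_n$ $A$-algebra.
\end{proposition}

\begin{proof}
Give the category of arrows of graded $A$-modules the pointwise tensor product. The arrow $Q \to \bM$ is an $E_{n+1}$ algebra in it, so its modules form a stably $E_n$-monoidal category. There we have a cofiber sequence
\[
(X \to 0) \lar (Q \to \bM) \lar (M \to \bM)
\]
with the unit in the middle. The groups (\ref{burklund}) for this sequence are the groups of $Q$-module maps
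\[
\Sigma^{k(n+1)-n-2-i}X^{\otimes_Q k} \lar \fib(M \to \bM) \simeq F.
\]
By Lemma \ref{module}, the source has an exhaustive filtration by free modules on objects $Z(r)$, where $r \geq 3k$ and $Z$ has dimension at most
\[
(2r-k)+k(n+1)-n-2=2r+(k-1)n-2 \leq 2r+\tfrac13n(r-1)-2.
\]
By (\ref{conn}), the space of maps from each of these free modules to $F$ is simply connected. So the groups vanish. Hence $M$ is an $E_n$ $Q$-algebra, and in particular an $E_n$ $A$-algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $B$ by its $p$-completion does not change $B/p^q$, so we assume that $B$ is $p$-complete. Choose $h \geq 1$ such that the fiber of $B \to L_h^fB$ is bounded above mod $p$. This fiber is a torsion spectrum, so it is itself bounded above, say by $b$.

Let $A^0=R(w)_+$, and forget the gradings. The maps $R_u \to \bS^\wedge$ give an $E_\infty$ map $A^0 \to B$ which sends $x$ to $p^q$. By Proposition \ref{local}(2) the map $A^0 \to A$ is an $L_h^f$-equivalence, so $A^0 \to L_h^fB$ extends to an $E_\infty$ map $A \to L_h^fB$. Both $A^0$ and $A$ are connective. By Proposition \ref{local}(1), the connectivity of the map between them tends to infinity with $q$. So for large $q$, the ring $A$ is obtained from $A^0$ by attaching $E_\infty$ cells of dimension greater than $b+1$. Hence the map $A \to L_h^fB$ lifts to an $E_\infty$ map $A \to B$ under $A^0$.

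By Proposition \ref{algebra}, $B \otimes_A A/x \simeq B/p^q$ is an $E_n$ $B$-algebra for $n=2q-2c_0-2$, provided that $q$ exceeds a bound depending on $p$, $h$ and $b$. Enlarging the constant in the theorem makes the statement vacuous for the remaining $q$.
\end{proof}

\begin{remark} \label{limits}
The localization is used only for the coranks greater than $J$ in Proposition \ref{lift}. If that proposition holds with $R$ in place of $\tR$, the rest of the argument shows that $\bS/p^q$ itself is $E_{2q-c}$. The first half of its proof gives this statement with a constant that depends on $N$, and we do not know how to remove the dependence. At $p=2$ the algebra $Q$ has a cell in weight $2$, and the slope $4/5$ in \textup{(\ref{adams})} becomes $2/3$, so the estimate in Proposition \ref{algebra} fails.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AGM} J.~F. Adams, J.~H. Gunawardena and H. Miller, \emph{The Segal conjecture for elementary abelian $p$-groups}, Topology 24 (1985).
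\bibitem{An08} V. Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. 12 (2008).
\bibitem{An09} V. Angeltveit, \emph{The cyclic bar construction on $A_\infty$ $H$-spaces}, Adv. Math. 222 (2009).
\bibitem{BDS} M. Brun, B.~I. Dundas and M. Stolz, \emph{Equivariant structure on smash powers}, arXiv:1604.05939.
\bibitem{Bu22} R. Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.
\bibitem{BHS} R. Burklund, J. Hahn and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, arXiv:1910.14116.
\bibitem{BHS2} R. Burklund, J. Hahn and A. Senger, \emph{Galois reconstruction of Artin-Tate $\mathbb{R}$-motivic spectra}, arXiv:2010.10325.
\bibitem{Ca84} G. Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984).
\bibitem{DrSi} A. Dress and C. Siebeneicher, \emph{The Burnside ring of profinite groups and the Witt vector construction}, Adv. Math. 70 (1988).
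\bibitem{GlLa} S. Glasman and T. Lawson, \emph{Stable power operations}, arXiv:2002.02035.
\bibitem{Ha17} J. Hahn, \emph{Nilpotence in $\mathbb{E}_n$-algebras}, arXiv:1707.00956.
\bibitem{HaWi} J. Hahn and D. Wilson, \emph{Redshift and multiplication for truncated Brown-Peterson spectra}, Ann. of Math. 196 (2022).
\bibitem{HoSm} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).
\bibitem{Kr18} A. Krause, \emph{Periodicity in motivic homotopy theory and over $BP_*BP$}, PhD thesis, Bonn, 2018.
\bibitem{KuLl} N.~J. Kuhn and C.~J.~R. Lloyd, \emph{Chromatic fixed point theory and the Balmer spectrum for extraspecial $2$-groups}, Amer. J. Math. 146 (2024).
\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem{MaRe} M. Mahowald and C. Rezk, \emph{Brown-Comenetz duality and the Adams spectral sequence}, Amer. J. Math. 121 (1999).
\bibitem{NiSc} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).
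\bibitem{Pa01} J.~H. Palmieri, \emph{Stable homotopy over the Steenrod algebra}, Mem. Amer. Math. Soc. 151 (2001).
\bibitem{Ps23} P. Pstr\c{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).
\bibitem{Qu71} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. 94 (1971).
\bibitem{Ra86} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.
\bibitem{Ra92} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, 1992.
\bibitem{St63} J.~D. Stasheff, \emph{Homotopy associativity of $H$-spaces I, II}, Trans. Amer. Math. Soc. 108 (1963).
\bibitem{Yu23} A. Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. 36 (2023).
\end{thebibliography}

\end{document}
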